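\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\curv}{\operatorname{curv}}

\title{Exponential mixing and periodic orbits of H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an ergodic SRB measure of a H\'enon map with Jacobian $0<|b|\le 1/3$. We prove that $\mu$ is exponentially mixing, up to a period, if and only if the unstable Lyapunov exponents of the saddles homoclinically related to $\mu$ are bounded away from zero. Both properties are equivalent to strong positive recurrence. No parameter is excluded, and nothing is assumed about critical points or tangencies. This is a two-dimensional counterpart of a theorem of Nowicki and Sands. The result holds for all area contracting $C^\infty$ surface diffeomorphisms whose Lyapunov dimension is smaller than the golden ratio, provided that the unstable direction is not transversally smooth. The proof plays the roughness of the unstable lamination against the smoothness of finite time stable directions.
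\end{abstract}

\tableofcontents

\section*{Introduction}

A uniformly hyperbolic attractor has the two following properties.

\paragraph{Periodic orbits} The unstable Lyapunov exponents of its saddles have a positive lower bound.

\paragraph{Mixing} Its SRB measure has exponential decay of correlations, up to a period.

\medskip
In dimension one these properties remain tied together in the presence of critical points. Nowicki and Sands \cite{NS} proved that they are equivalent for S-unimodal maps, where they characterize the Collet--Eckmann maps. This was extended to rational maps by Przytycki, Rivera-Letelier and Smirnov \cite{PRS}, and to multimodal maps by Rivera-Letelier \cite{RL}. These theorems say what a non-uniformly hyperbolic one-dimensional map is, without reference to a construction of parameters.

The model in dimension two is the H\'enon family
\[f_{a,b}(x,y)=(1-ax^2+y,\;bx).\]
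For very small $b$, Benedicks and Carleson \cite{BC} selected a set of parameters of positive measure. For these maps Benedicks and Young built an SRB measure and proved that it mixes exponentially \cite{BY93,BY00}; see also \cite{Yo,WY}. Answering a question of Carleson, Berger \cite{Be} proved that all the invariant measures of a strongly regular H\'enon-like map have an exponent larger than a positive constant. In these works each property is deduced from an inductive control of the critical orbits. Neither is deduced from the other.

For the measure of maximal entropy, which is the main subject of \cite{Be}, the selection of parameters has become unnecessary. Buzzi, Crovisier and Sarig proved finiteness, and exponential mixing up to a period, for every $C^\infty$ surface diffeomorphism of positive entropy \cite{BCS1,BCS2,BCS3}. Luo and Yang \cite{LuY} treated H\"older potentials whose oscillation is less than the entropy. For SRB measures there is the existence theorem of Burguet \cite{Bu}, but some assumption is needed to get a rate of mixing, as is noted in \cite{BCS3}. A sufficient condition for partially hyperbolic maps was recently given in \cite{COSY}. We show that for H\'enon maps the condition on periodic orbits is both necessary and sufficient.

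An ergodic measure $\mu$ is \emph{SRB} if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds. We denote by $\lambda^-\le\lambda^+$ the Lyapunov exponents, and by $X(\mu)$ the set of ergodic hyperbolic measures homoclinically related to $\mu$. Put
\[\chi(\mu)=\inf\{\lambda^+(p):\ p\text{ is a periodic saddle in }X(\mu)\}.\]

\begin{thm}[Main result]\label{A}
Let $a\in\R$ and $0<|b|\le1/3$. For every ergodic SRB measure $\mu$ of $f_{a,b}$, the following are equivalent:
\begin{enumerate}
\item[(1)] $\chi(\mu)>0$;
\item[(2)] $\mu$ is strongly positively recurrent;
\item[(3)] $\mu$ is exponentially mixing up to a period.
\end{enumerate}
\end{thm}

This range contains H\'enon's value $b=0.3$. The existence of $\mu$ is a hypothesis of the theorem.

The measure $\mu$ is \emph{exponentially mixing up to a period} if there are $l\ge1$, an ergodic component $\mu_0$ of $\mu$ for $f^l$, and constants $C$ and $\vartheta<1$, such that for all Lipschitz functions
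\[\Big|\int\varphi\cdot\psi\circ f^{ln}\,d\mu_0-\int\varphi\,d\mu_0\int\psi\,d\mu_0\Big|\le C\vartheta^{ln}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}.\]

A \emph{$(\chi_0,\epsilon)$-Pesin block} is a set of points $x$ with an invariant splitting along their orbits, such that $\|Df^m|E^s(f^nx)\|$ and $\|Df^{-m}|E^u(f^nx)\|$ are at most $Ce^{-\chi_0m+\epsilon|n|}$ for all $m\ge0$ and $n\in\mathbb Z$, with $C$ independent of $x$. Following \cite{BCS3}, we call $\mu$ \emph{strongly positively recurrent} if there is $\chi_0>0$ with the following property. For every $\epsilon>0$, some $(\chi_0,\epsilon)$-Pesin block has mass bounded from below for all $\nu\in X(\mu)$ with $\lambda^+(\nu)-h(\nu)$ small enough.

Theorem \ref{A} is a case of a statement on general surfaces. Let $p$ be a saddle with multipliers $|\mathsf s|<1<|\mathsf u|$ and $|\mathsf{su}|<1$. Over $W^s(p)$, the action on tangent lines has an attracting point $E^u(p)$, with multipliers $\mathsf s$ and $\mathsf s/\mathsf u$. As $\mathsf s^2<|\mathsf s/\mathsf u|$, this sink is smoothly linearizable. Its weak axis defines a smooth invariant line field $\mathcal L_p$ along $W^s(p)$. We say that $\mu$ is \emph{transversally smooth} if, for every saddle $p\in X(\mu)$, the unstable direction is equal to $\mathcal L_p(q)$ at every transverse homoclinic point $q\in W^s(p)$ of the orbit of $p$. This is a very degenerate situation. It fails robustly after a $C^\infty$-small rotation of the unstable manifold at one homoclinic point.

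\begin{thm}\label{B}
Let $\mu$ be an ergodic SRB measure of a $C^\infty$ diffeomorphism $f$ of a closed surface, or of a H\'enon map. Assume that $\lambda^++\lambda^-<0$ for every ergodic measure on $\operatorname{supp}\mu$, and that over these measures
\begin{equation}\tag{D}
\sup\Big(1+\frac{\lambda^+}{|\lambda^-|}\Big)<\frac{1+\sqrt5}2 .
\end{equation}
If $f$ is not a H\'enon map, assume also that $\mu$ is not transversally smooth. Then (1), (2) and (3) are equivalent.
\end{thm}

The implication (2)$\Rightarrow$(3) is due to Buzzi, Crovisier and Sarig \cite[Theorem G]{BCS3}; see also \cite[\S8]{COSY}. By the same theorem, (2) gives large deviation estimates and the almost sure invariance principle for H\"older observables. For $t$ near $1$, it also gives a unique equilibrium state in $X(\mu)$ for $-t\log\|Df|E^u\|$, with pressure analytic in $t$. These are the potentials of the question of Pesin, Senti and Zhang recorded in \cite{Be}. In our setting all of this follows from the periodic data alone, or from exponential mixing alone. Another consequence is the following invariance.

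\begin{cor}\label{Cor}
Let $(f,\mu)$ and $(f',\mu')$ satisfy the hypotheses of Theorem \ref{A} or \ref{B}. Suppose that a H\"older homeomorphism from $\operatorname{supp}\mu$ onto $\operatorname{supp}\mu'$ conjugates the dynamics. If $\mu$ is exponentially mixing up to a period, then so is $\mu'$.
\end{cor}

The conjugacy is not required to send $\mu$ to $\mu'$.

\section*{Structure of the paper}

\paragraph{In Section \ref{s1},} we prove (3)$\Rightarrow$(1). We reduce (1)$\Rightarrow$(2) to Proposition \ref{main}, which says that a measure almost satisfying the entropy formula is close to $\mu$, together with its unstable direction. If this fails, typical orbits spend a definite proportion of time in long intervals where the unstable direction does not grow. These are the neutral blocks of \cite{BCS2}. In dimension one, such a block can be closed into a periodic orbit of small exponent. In dimension two, the block may come from a very flat tangency. To reach that tangency an orbit must first follow a long expanding past, and so closing gives nothing. Ruling this out is the main difficulty.

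\paragraph{In Section \ref{s2},} we organize the iterates of an unstable arc into a tree and count its branches. This is a version of Yomdin's theory \cite{Yom}, close to the reparametrizations of Burguet \cite{Bu} and to the decomposition of \cite{BCS2}.

\paragraph{In Section \ref{s3},} we deal with the tangencies. When the area is contracted, the unstable direction is in general not $C^2$ transversally; low regularity of this kind is classical for Anosov systems \cite{Ha}. A finite time stable direction is smooth. So the two can agree only on a set of pasts of reduced entropy. This argument stops working once the future of the orbit has revealed its past, and that can happen at many nested scales. But revealing the past takes time. Comparing an interval with those nested in it, we obtain an inequality $e_*\le d(1+d)e_*$, where $1+d$ bounds the dimension in (D). This is the origin of the golden ratio.

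\paragraph{In Section \ref{s4},} we close a neutral block.

\paragraph{In Section \ref{s5},} we treat transversally smooth H\'enon maps by complex analysis. We show that all the saddles of $X(\mu)$ then have the same exponent.

\paragraph{The appendices} contain the proofs of a subdivision lemma, of the entropy bound for smooth line fields, and of an extension lemma for holomorphic functions.

\paragraph{Open questions} Our method does not go beyond (D).

\begin{ques}
Does Theorem \ref{A} hold for $1/3<|b|<1$, without assuming (D)? Is there a counterpart for area preserving maps?
\end{ques}

\begin{ques}
Is (1) invariant under topological conjugacy of H\'enon attractors, as it is for interval maps?
\end{ques}

\section{Reduction to a continuity statement}\label{s1}

\subsection{Setting}

We work under the hypotheses of Theorem \ref{B}, on a closed surface $M$. A H\'enon map is modified outside a large disc so that it extends to the sphere. Put $H=\operatorname{supp}\mu$, $X=X(\mu)$, $\chi=\chi(\mu)$ and $\lambda=\lambda^+(\mu)=h(\mu)$. We use two known facts.
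\begin{itemize}
\item The set $H$ is the homoclinic class of the saddles of $X$. It supports every measure of $X$, and no SRB measure other than $\mu$. Every ergodic measure of positive entropy on $H$ belongs to $X$ \cite[Theorem 2 and \S1.3]{BCS1}.
\item The exponents of a measure of $X$ are limits of exponents of saddles of $X$, by Katok's closing lemma \cite{Ka}.
\end{itemize}

By the semi-uniform subadditive ergodic theorem \cite{SS}, and after a conformal change of metric, there are $\beta,\rho>0$ such that on $H$, for all $n\ge0$,
\begin{equation}\label{rho}
|\det Df|\le e^{-\beta},\qquad \|Df^n\|\le C|\det Df^n|^{-\rho},\qquad d(1+d)<1\quad\text{for }d=\frac\rho{1+\rho}.
\end{equation}

Let $\hat f$ be the action of $f$ on the projective tangent bundle $\hat M$. For $\nu\in X$, let $\hat\nu$ be its image under $x\mapsto\hat x=(x,E^u(x))$. Sections \ref{s2} to \ref{s5} prove the following.

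\begin{prop}\label{main}
Assume $\chi>0$. If $\nu_k\in X$ and $\lambda^+(\nu_k)-h(\nu_k)\to0$, then $\hat\nu_k\to\hat\mu$.
\end{prop}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}[Proof of (1)$\Rightarrow$(2)]
The passage from convergence of the exponents to Pesin blocks is that of \cite{BCS3}. Let $\nu_k$ be as in Proposition \ref{main}. Then $\nu_k\to\mu$ and both exponents converge. The lifts of $\nu_k$ by $E^s$ converge to the lift of $\mu$ by $E^s$, which is the only lift of $\mu$ with exponent $\lambda^-(\mu)$.

Fix a small $\delta>0$. Choose $n_0$ so that the inequalities $\|Df^{n_0}|E^u\|>e^{\lambda n_0/2}$ and $\|Df^{n_0}|E^s\|<e^{-\lambda n_0/2}$ hold with $\mu$-probability greater than $1-\delta^2$. They then do so for $\nu_k$ with $k$ large. Let $\Pi$ be the set of points for which, for every $n$, they fail at no more than $\delta n$ times in $[-n,n]$. By the maximal inequality, $\nu_k(\Pi)>1/2$. Averaging over residues modulo $n_0$ shows that $\Pi$ is a $(\lambda/4,C\delta)$-Pesin block, with $C$ depending only on $f$. The block does not depend on the sequence $(\nu_k)$, so (2) holds.
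\end{proof}

\begin{proof}[Proof of (3)$\Rightarrow$(1)]
Every saddle orbit of $X$ contains a point $p$ whose stable manifold crosses transversally the unstable manifolds of a set of positive $\mu_0$-measure. Let $g=f^{li}$ fix $p$, with multipliers $\mathsf u\ge2$ and $0<\mathsf s\le1/2$. In $C^1$ linearizing coordinates put $A_n=\{|x|\le\mathsf u^{-n},\ |y|\le1\}$ and $a_n=\mu_0(A_n)$. Then $a_n\to0$, since $\mu(W^s(p))=0$. The SRB property gives $a_n\ge c\,\mathsf u^{-n}$.

Take $0\le\varphi_n\le1$ with Lipschitz norm $O(\mathsf u^n)$, equal to $1$ on $A_n$ and supported in $g^{-1}A_{n-2}$. Since $A_{n+m}\subset A_n\cap g^{-m}A_n$,
\[a_{n+m}\le a_{n-2}^2+C\mathsf u^{2n}\vartheta^{lim}.\]
Suppose $\vartheta^{li}<\mathsf u^{-8}$. Taking $m=\lceil n/2\rceil$, we get $a_{\lceil3n/2\rceil}\le2a_{n-2}^2$ for large $n$. By iteration, $a_n$ decays faster than any exponential along a subsequence. This contradicts the lower bound. Hence $\lambda^+(p)\ge|\log\vartheta|/8$.
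\end{proof}

As (2)$\Rightarrow$(3) is known, this proves Theorem \ref{B}.

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{Cor}}

\begin{proof}[Proof of Theorem \ref{A}]
We check (D). We have $a\neq0$, and in the variable $z=ax$ the orbits satisfy $z_{n+1}=a-z_n^2+bz_{n-1}$. If $a>(5+2\sqrt5)(1+|b|)^2/4$, the nonwandering set is a hyperbolic Cantor set \cite{DN} and there is no SRB measure. Otherwise, along a bounded orbit $Z=\sup|z_n|$ satisfies $Z^2\le a+(1+|b|)Z$, so $2Z\le(2+\sqrt5)(1+|b|)<5.65$. Tangent vectors satisfy $|\xi_{n+1}|\le5.65|\xi_n|+|\xi_{n-1}|/3$. Thus $\lambda^+\le\log5.71<1.6\log3$. Since $|\lambda^-|=\lambda^++\log(1/|b|)$, we get $\lambda^+/|\lambda^-|\le8/13<(\sqrt5-1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Every saddle of $X$ lies in a horseshoe, so $\chi$ is also the infimum of $\lambda^+$ over the ergodic measures of positive entropy on $H$. The same holds for $\mu'$. Let $\nu$ be such a measure, $\nu'$ its image, and $\theta$ the H\"older exponent. For $\nu$-almost every $x$ there is $y\ne x$ in $H\cap W^u(x)$. The backward orbits of the images of $x$ and $y$ approach each other at exponential rate at least $\theta\lambda^+(\nu)$. So they lie on one unstable manifold of $\nu'$, where the exact rate is $\lambda^+(\nu')$. Hence $\chi(\mu')\ge\theta\chi(\mu)$.
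\end{proof}

\section{The tree of an unstable arc}\label{s2}

From now on $\chi>0$ and $(\nu_k)$ is as in Proposition \ref{main}. We write $\lambda_k\ge\chi$ and $h_k$ for the exponent and the entropy of $\nu_k$, and we pass to subsequences freely. A set of points is identified with its set of visiting times along a $\nu_k$-typical orbit. It is \emph{negligible} if its $\nu_k$-measure tends to $0$.

\subsection{The derivative along an orbit}

Let $x$ be $\nu_k$-typical and $x_t=f^t(x)$. Define
\begin{gather*}
S(t)=\log\|Df^t|E^u(x)\|,\qquad R(t)=\max_{s\le t}S(s),\qquad D=R-S,\\
B(t)=-\log|\det D_xf^t|,\qquad N=S+B,\qquad P=S+N.
\end{gather*}
For each of these functions we write $F(s,t)=F(t)-F(s)$. A time $t$ is a \emph{record} if $D(t)=0$.

In orthonormal frames whose first vector is in $E^u$, the map $D_{x_s}f^{t-s}$ is triangular, with diagonal entries $\pm e^{S(s,t)}$ and $\pm e^{-N(s,t)}$. Thus $N$ measures the contraction normal to the unstable leaf, and $P$ measures the attraction of other directions to $E^u$. A deep fall of $P$ is an approximate tangency. Multiplying triangular matrices gives, for $s$ and $t$ in either order,
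\begin{equation}\label{norm}
\|D_{x_s}f^{t-s}\|\le C\sum_{v\text{ between }s\text{ and }t}e^{N(s)+S(t)-P(v)} .
\end{equation}
By \eqref{rho}, for $s\le t$,
\begin{equation}\label{speed}
S(s,t)\le\rho B(s,t)+C,\qquad -N(s,t)\le\rho B(s,t)+C,\qquad B(s,t)\ge\beta(t-s).
\end{equation}

\subsection{Straight curves}

The following lemma is proved in Appendix \ref{aA}.

\begin{lemm}\label{subdiv}
Let $A\ge2$, and let $v:[-1,1]\to\R^m\setminus\{0\}$ satisfy $\|v\|_{C^r}\le A\min|v|$. Then $[-\frac12,\frac12]$ is covered by the middle halves of at most $C_rA^{1/r}\log A$ intervals $J\subset[-1,1]$, with $C_r^{-1}A^{-3}\le|J|\le1$, such that
\[|J|^i\max_J|v^{(i)}|\le\tfrac1{10}\min_J|v|\qquad(1\le i\le r).\]
\end{lemm}

Embed $M$ and $\hat M$ isometrically in a Euclidean space. Given a small $\eta>0$, we choose in this order a large integer $r\ge1/\eta$, a large integer $K$, and a small $\eps>0$. Constants denoted by $C$ depend neither on $\eta$ nor on $k$. Constants denoted by $C_\eta$ do not depend on $k$.

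\begin{defi}
An immersed curve $\gamma$ in $M$ or $\hat M$, parametrized by $[-1,1]$, is \emph{straight} if $\max|\gamma'|\le\eps$ and $\max|\gamma^{(i)}|\le\frac1{10}\min|\gamma'|$ for $2\le i\le r+1$. Its \emph{core} is $\gamma([-\frac12,\frac12])$.
\end{defi}

Subarcs are always reparametrized affinely, so they remain straight. Let $g$ be $f^{\pm K}$ or $\hat f^{\pm K}$. For $\eps$ small, Lemma \ref{subdiv} applies to $(g\circ\gamma)'$ with $A=e^{CK}$. It gives at most $e^{\eta K}$ pieces of $g\circ\gamma$, which are straight except that their speed may exceed $\eps$. If it does, we \emph{cut} the piece: we cover its core by the cores of $q\le C\cdot\text{speed}/\eps$ equally spaced subarcs, of speed between $\eps/C$ and $\eps$. Otherwise we keep the piece and put $q=1$.

The resulting curves are the \emph{children} of $\gamma$. Their parameter intervals have relative length between $e^{-CK}$ and $\min(1/2,C/q)$. By iteration we get a tree. To each point of the core of $\gamma$ we assign a branch whose cores contain its orbit. Two remarks will be used repeatedly.
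\begin{itemize}
\item[(T1)] If each child is given the weight $e^{-\eta K}/q$, the weights of the children of a node have sum at most $1$.
\item[(T2)] If the next point of the orbit is known up to $4\eps$, there are at most $e^{2\eta K}$ possible children. Indeed each piece is nearly a segment, so boundedly many of its subarcs meet a given $4\eps$-ball.
\end{itemize}
Whenever the tree is used, times are rounded to multiples of $K$. This changes each estimate by a factor $C_\eta$, and we do not mention it again.

\subsection{Counting branches}

Take as root a straight arc in a typical unstable manifold of $\nu_k$, whose core has positive conditional measure. Let $x$ be typical for this conditional measure. Let $\gamma_t$ be its node at time $t$, and $q_t$ the value of $q$ at the step leaving $\gamma_t$. Write the speed of $\gamma_t$ at $x_t$ as
\[\ell_t=\eps\,e^{S(t)-U(t)}.\]
Then $e^{-U(t)}$ is proportional to the length of the parameter interval, and $U$ is increasing. Let $R_K(t)$ be the maximum of $S$ over the multiples of $K$ in $[0,t]$. It differs from $R(t)$ by at most $C_\eta$ for large $t$. As $\ell_t\le\eps$, we have $U\ge R_K$, and therefore
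\begin{equation}\label{q}
\log q_t\le\big(S(t+K)-U(t)\big)^++C\le R_K(t,t+K)+C .
\end{equation}

The conditional measure has pointwise dimension $h_k/\lambda_k$ \cite{LY}, and the parameter interval of $\gamma_n$ has length $O(e^{-S(n)})$. The Borel--Cantelli lemma gives the following.
\begin{itemize}
\item[(T3)] Let $\delta>0$, and for each $n$ let $\mathcal F_n$ be a family of at most $e^{(h_k-\delta)n}$ nodes at time $n$. For almost every $x$, we have $\gamma_n\notin\mathcal F_n$ for all large $n$.
\end{itemize}

We say that orbit segments of a certain kind can be \emph{listed at cost $c$} if each of them stays within $4\eps$ of a member of a family of at most $e^c$ orbit segments. The family may depend on the length and on the integer part of $c$, but not otherwise on $x$. The next lemma says that $R(s,t)$ is the least possible cost for most intervals $[s,t]$.

\begin{lemm}\label{saving}
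Let $\kappa>0$, and let $\eta$ be small in terms of $\kappa$. There is $n_0$ such that the following event has conditional measure zero for large $k$: for infinitely many $n$, the interval $[0,n]$ contains disjoint intervals $[s,t]$, each of length at least $n_0$ and of total length at least $\kappa n$, on which the orbit of $x$ can be listed at cost $R(s,t)-\kappa(t-s)$.
\end{lemm}

\begin{proof}
We count the possible nodes $\gamma_n$, assuming $R(n)\le(\lambda_k+\eta)n$. If $n_0$ is large, there are at most $e^{\eta n}$ choices for the intervals and for the integer parts of the $R(s,t)$. There are then at most $\exp(\sum R(s,t)-\kappa^2n)$ choices of listed segments. Inside the intervals we use (T2). Outside we use (T1) and \eqref{q}. This leaves at most $\exp(R(n)-\sum R(s,t)+C\eta n)$ branches. The total is at most $e^{(\lambda_k-\kappa^2+C\eta)n}$. Since $\lambda_k-h_k\to0$, (T3) applies.
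\end{proof}

\subsection{The limit measure and good times}

Let $\phi(x,E)=\log\|Df|E\|$. The pair $(\hat x_t,D(t))$ evolves under the continuous map $(z,D)\mapsto(\hat fz,(D-\phi(z))^+)$ of the compact space $\hat M\times[0,\infty]$. The increment $R(t,t+1)$ is the value of the continuous function $\phi_R=(\phi-D)^+$. We lift $\nu_k$ and $\mu$ to invariant measures $\bar\nu_k$ and $\bar\mu$ on this space, and we assume that $\bar\nu_k\to\omega$.

\begin{prop}\label{limit}
We have $\omega=c_*\bar\mu+\omega_0$, where $c_*=\lim\lambda_k/\lambda>0$, and $\omega_0$ is an invariant measure on which $\phi_R$ vanishes almost everywhere.
\end{prop}

\begin{proof}
We have $\int\phi_R\,d\omega=\lim\lambda_k$. Consider an ergodic component on which $\phi_R$ has mean $e>0$. Records are recurrent, so $D$ is determined by the past of $z$, and $\phi$ has mean $e$. Since the area is contracted, the component is the lift of its projection $\nu$ to $H$, and $e=\lambda^+(\nu)$.

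Suppose $h(\nu)<e$ for a set of components of positive measure. By the theorems of Birkhoff and Shannon--McMillan--Breiman, there is $\kappa>0$ with the following property. For each $\eps$ and all large $n$, there is an open set of $\omega$-measure greater than $\kappa$ whose orbit segments of length $n$ in $M$ can be listed at cost $R(0,n)-\kappa n$. This set has $\bar\nu_k$-measure greater than $\kappa$ for large $k$, which contradicts Lemma \ref{saving}. Thus $h(\nu)=\lambda^+(\nu)$ for almost every such component. So $\nu$ is SRB \cite{LY}, and $\nu=\mu$.
\end{proof}

\emph{To prove Proposition \ref{main}, it remains to show that $c_*=1$.}

Let $\mathcal G_n$ be the closed subset of $\hat M\times[0,\infty]$ defined, at a time $j$, by
\begin{equation}\label{good}
S(j,t)\ge\tfrac\lambda2(t-j)-L\quad\text{and}\quad P(t)-R(t)\ge N(j)-L\qquad(j\le t\le j+n).
\end{equation}
The second condition reads $N(j,t)-D(t)\ge-L$. We fix $L$ so large that $\bar\mu(\mathcal G_\infty)>0$, and so that the boundaries of the sets $\mathcal G_n$ are $\omega$-null. For a constant $T_0$, the points of $\mathcal G_{T_0}$ satisfy $R(j,j+T_0)\ge1$. Hence $\omega_0(\mathcal G_{T_0})=0$. Choose $L_k\to\infty$ so slowly that $\bar\nu_k(\mathcal G_{L_k})\to\omega(\mathcal G_\infty)$.

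\begin{defi}
The visiting times to $\mathcal G_{L_k}$ are called \emph{good}. Their set is denoted by $G$.
\end{defi}

The restriction of $\bar\nu_k$ to $\mathcal G_{L_k}$ converges to the restriction of $c_*\bar\mu$ to $\mathcal G_\infty$. Together with the ergodicity of $\bar\mu$, this gives:
\begin{itemize}
\item[(G1)] If $j$ is good, then $D(j)\le L$ and $R(j,j+T_0)\ge1$.
\item[(G2)] If $O$ is open and $\bar\mu(O)>1-\delta$, the good times spent outside $O$ have density less than $\delta$ for large $k$.
\item[(G3)] Let $G'$ be $G$ minus a negligible set. Sum $R(t,t+1)$ over the times $t$ for which $[t,t+T]$ misses $G'$. Per unit of time, this sum tends to $0$ when $k\to\infty$ and then $T\to\infty$.
\item[(G4)] If $c_*<1$, there are $n_k\to\infty$ such that the gaps of $G$ longer than $n_k$ have density at least $(1-c_*)/2$.
\end{itemize}

\subsection{Regular times}

After most good times, the arcs $\gamma_t$ are nearly as long as the derivative allows.

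\begin{lemm}\label{regular}
Let $k$ be large. Outside a set of upper density $C\sqrt\eta$, every good time $j$ satisfies
\begin{equation}\label{reg}
U(t)\le R(t)+\sqrt\eta\,(t-j)+C_\eta\qquad\text{for all }t\ge j .
\end{equation}
\end{lemm}

Such good times are called \emph{regular}.

\begin{proof}
Let $w_t\ge0$ be the difference between the right and left ends of \eqref{q}. By (T1) and (T3), $\sum_{t<n}\log q_t\ge(h_k-\eta-o(1))n$. So $\sum_{t<n}w_t\le3\eta n$ for large $n$, and a cut occurs between $n$ and $2n$.

Put $E=U-R_K\ge0$. Since $U(t,t+K)\ge\log q_t-C$, the function $E$ decreases by at most $w_t+C$ at each step. Just after a cut, $E\le C$. As $C\le\eta K$, the total variation of $E$ on $[0,n]$ is at most $C\eta n$ for large $n$.

Apply the maximal inequality. Outside a set of $j$ of upper density $C\sqrt\eta$, the sum of $w$ and the variation of $E$ on every interval $[j,t]$ are at most $\sqrt\eta(t-j)+C_\eta$. If $j$ is good, $R_K$ grows at rate at least $\lambda/2>\sqrt\eta$ on $[j,j+L_k]$. So a cut occurs within time $C_\eta$ after $j$. Thus $E(j)\le C_\eta$, and \eqref{reg} follows.
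\end{proof}

\subsection{Boxes}

Fix a time $j$ and a small $\theta>0$, and put $H_t=e^{-N(j,t)+\eta(t-j)}$. Write $x_t=\gamma_t(s_t)$, and let $\vec n_t$ be a unit normal to $\gamma_t$ at $x_t$. In the exponential chart at $x_t$, define the box $Q_t$ by
\[(\xi,y)\in[-1,1]^2\longmapsto\gamma_t(s_t+\theta\xi)+y\,\theta^{3/2}H_t\,\vec n_t .\]
A \emph{horizontal curve} of $Q_t$ is a graph over $\xi\in[-1,1]$ of height and slope at most $1/2$.

\begin{lemm}\label{boxes}
Let $\theta$ be small in terms of $\eta$, and suppose that $\ell_t\ge\theta^{1/4}H_t$ for $j\le t\le j'$. In the coordinates of two consecutive boxes, $f^K$ is $C_\eta\theta^{1/4}$-close in $C^1$ to
\[(\xi,y)\mapsto\big(e^{U(t,t+K)}\xi,\ \pm e^{-\eta K}y\big).\]
In particular, every horizontal curve of $Q_j$ has a subarc which follows the boxes and is mapped onto a horizontal curve of $Q_{j'}$.
\end{lemm}

\begin{proof}
On the axis $y=0$ the map is exactly $\xi\mapsto e^{U(t,t+K)}\xi$, and this factor lies in $[2,C_\eta]$. At the origin the normal derivative is exactly $\pm e^{-\eta K}$. The off-diagonal term is bounded by $C_\eta$ times the ratio $\theta^{3/2}H_t/(\theta\ell_t)\le\theta^{1/4}$ of the thickness of the box to its length. The variation of the derivative over the box is bounded by the same quantity plus $C_\eta\theta$, because the curves $\gamma_t$ are straight. The last assertion is the usual graph transform.
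\end{proof}

A curve of bounded curvature, with a tangent line within $2\theta^2$ of $\hat x_j$, is horizontal in $Q_j$ when $\theta$ is small. Indeed it deviates from $\gamma_j$ by $O(\theta^2)$ over the box.

For a good time $j$, let
\[u(j)=\min\{t\ge j:\ P(t)-R(t)<N(j)-L\}\in(j+L_k,\infty].\]

\begin{lemm}\label{list}
Let $j$ be regular, $j<t<u(j)$ and $n\ge t-j$. Lemma \ref{boxes} applies on $[j,t]$ with $\theta=C_\eta^{-1}e^{-8\sqrt\eta n}$. The orbit of $\hat x$ on $[j,t]$ can be listed at cost $R(j,t)+C\sqrt\eta n+C_\eta$. Each entry of the list is a geodesic segment with a marked point. For the entry assigned to $x$, the segment is horizontal in $Q_j$ and the marked point follows the boxes.
\end{lemm}

\begin{proof}
For $j\le s\le t$ we have $D(s)\le N(j,s)+L$. With \eqref{reg} this gives $\ell_s\ge C_\eta^{-1}e^{-2\sqrt\eta n}H_s$. Take geodesic segments tangent to the $O(\theta^{-6})$ points of a $\theta^2$-net of $\hat M$. One of them is horizontal in $Q_j$. The subarc given by Lemma \ref{boxes} has length at least $\theta\ell_je^{-U(j,t)-\eta n}\ge\theta^2e^{-R(j,t)}$. We mark points at this spacing on every segment. A marked point of the subarc, with its tangent line, stays within $C_\eta\theta^{1/4}\le\eps$ of the orbit of $\hat x$.
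\end{proof}

\section{Tangencies}\label{s3}

In this section and the next one, $\mu$ is not transversally smooth. Our aim here is the following.

\begin{prop}\label{open}
The good times $j$ with $u(j)<\infty$ are negligible.
\end{prop}

The lack of smoothness is used only through the next statement, proved in Appendix \ref{aB}. It says that a smooth family of tangent lines contains an exponentially small part of the typical pasts.

\begin{prop}\label{rough}
There are $\alpha>0$ and compact sets $A_T\subset\hat M$ with $\hat\mu(A_T)\to1$, such that the following holds for every small $\eta$ and all $T$ large in terms of $\eta$. Let $\gamma$ be a straight curve in $\hat M$. Consider the points of its core which are within $e^{-T^2}$ of $A_T$. Their orbits on $[-T,0]$ are $\eps$-shadowed by at most $e^{(\lambda-\alpha)T}$ orbit segments.
\end{prop}

\subsection{The time at which the past is revealed}

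\begin{defi}
For a good time $j$, let $m(j)$ be the first time $t$ for which some $v\in[j,t]$ satisfies
\begin{equation}\label{m}
P(v)+L<N(j)+\min\big(R(v),S(t)\big).
\end{equation}
\end{defi}

In view of \eqref{norm}, this is the first time when a transverse displacement of unit size at time $j$ may have become visible again. Any $v$ in \eqref{m} satisfies $v\ge u(j)$. Conversely, if $t\ge u(j)$ is a record, then $m(j)\le t$. So $m(j)$ is finite exactly when $u(j)$ is, and
\begin{equation}\label{norecord}
\text{there is no record in }[u(j),m(j)).
\end{equation}

We first show that $P$ does not fall much below $P(j)$ before the time $m(j)$.

\begin{prop}\label{key}
Let $\kappa>0$. Let $E_\kappa$ be the set of good times $j$ for which some $\tau\in(j,m(j))$ satisfies $P(j,\tau)<-\kappa(\tau-j)-L$. Then $E_\kappa$ is negligible.
\end{prop}

\begin{proof}
Suppose that $E_\kappa$ has density at least $\delta>0$ along a subsequence. We will contradict Lemma \ref{saving}. The constants $\kappa'$ and $\kappa''$ below depend only on $\kappa$, $\delta$ and the dynamics. After them we choose $\eta$ small, then $T$ large, then $k$ large.

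For $j\in E_\kappa$, let $\tau=\tau(j)$ be the first time as in the statement, let $n=\tau-j$, and let $t_*$ be the last record not exceeding $\tau$. Since $R(\tau)\ge S(j)$, we have $u(j)\le\tau$. By (G1) and \eqref{norecord},
\[j<t_*<u(j)\le\tau,\qquad n>L_k .\]
Moreover $S(j,\tau)=\frac12\big(P(j,\tau)-B(j,\tau)\big)\le-\beta n/2$. So $\tau-t_*\ge n/C$.

\medskip\noindent\emph{Step 1: most $j$ are preceded by many similar times.}
Call $j\in E_\kappa$ a \emph{site} if it is regular, if $\hat x_j$ is within $e^{-T^2}/2$ of $A_T$, and if $R(j-T,j)\ge(\lambda-\alpha/2)T$. By (G2) and Lemma \ref{regular}, the sites have lower density at least $\delta/2$. A site has \emph{scale} $i$ if $2^i\le n<2^{i+1}$.

Choose $\kappa'\le1/2$ with $\|D\hat f^{-1}\|^{\kappa'}\le e^{\kappa/4}$. For each $i$, divide time into cells of length $\kappa'2^i$. In each cell, discard the first $\kappa''2^i$ sites of scale $i$.

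Every site of scale $i$ lies within $2^{i+1}$ of the beginning $t_*$ of a gap between records, and this gap has length $g\ge2^i/C$. So a gap of length $g$ accounts for at most $C/\kappa'$ cells at each scale with $2^i\le Cg$. It therefore accounts for at most $C\kappa''g/\kappa'$ discarded sites. For $\kappa''$ small, the remaining sites have lower density at least $\delta/4$.

Let $j$ be a remaining site. In its cell we can choose sites of the same scale
\[t_1<\dots<t_l=j,\qquad t_{i+1}-t_i\ge2T,\qquad l=\lceil\kappa''n/(5T)\rceil .\]
There is a record in $(j,j+T_0]$, and $m(t_i)>\tau(t_i)>j+T_0$. By \eqref{norecord},
\begin{equation}\label{fresh}
u(t_i)>j\qquad\text{for all }i.
\end{equation}
We now list the orbit of $x$ on $[t_1,\tau]$.

\medskip\noindent\emph{Step 2: a transversal curve of low cost.}
Apply Lemma \ref{list} to $[j,t_*]$, with $\theta=C_\eta^{-1}e^{-8\sqrt\eta n}$. At cost $R(j,\tau)+C\sqrt\eta n$ we know a curve which contains a horizontal curve of $Q_{t_*}$, and a marked point on this horizontal curve.

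Take the subarc of $\gamma_\tau$ with parameter within $\theta$ of $s_\tau$, and pull it back to time $t_*$. By \eqref{reg} and $S(t_*)=R(\tau)$, the resulting arc has length at least $\theta^2$. In a fixed family of $\theta^{-C}$ geodesic segments of length $\eps$, one segment $\Gamma$ crosses this arc in its own core, at an angle at least $\pi/4$. Call the crossing point $x'_{t_*}$. Its orbit $x'_t$, with the tangent line to the leaf, is within $C_\eta\theta$ of $\hat x_t$ for all $t\le\tau$. The increments of $S$ and $N$ along the two orbits agree on $[j,\tau]$ up to $C_\eta$.

The horizontal curve crosses $\Gamma$ once. Starting from the marked point, this crossing is determined up to two choices. It lies within $C\theta^{3/2}H_{t_*}$ of $x'_{t_*}$. Hence, at an additional cost $C\sqrt\eta n$, we know a subsegment $\Gamma'\subset\Gamma$ of length comparable to $\theta e^{-N(j,t_*)}$ whose core contains $x'_{t_*}$.

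For $t\in[j,\tau]$ and $v$ between $t$ and $t_*$, we claim that
\[N(j)+S(t)-P(v)\le L .\]
If $t\le v\le t_*$, this follows from $S(t)\le R(v)$ and $v<u(j)$. If $t_*\le v\le t$, it follows from $S(t)\le R(v)$ and $t<m(j)$. By \eqref{norm}, all the iterates of $\Gamma'$ between the times $j$ and $\tau$ have speed at most $C_\eta n\theta\ll\eps$ at $x'_t$.

Run the tree of $\Gamma'$ forward to time $\tau$. Then run the tree of the resulting subsegment backward from $t_*$ to $j$. No cut occurs along the branch of $x'$. So, at an additional cost $2\eta n$, we know a subsegment of $\Gamma'$ whose iterates $\Gamma_t$, for $j\le t\le\tau$, are straight, have speed at least $e^{-Cn}$, and contain $x'_t$ in their cores.

\medskip\noindent\emph{Step 3: a smooth line field along this curve.}
Describe a line at $x'_t$ by the cotangent $\zeta$ of its angle with the leaf. Pulling back from time $\tau$ to time $j$ is an affine map of $\zeta$. Its slope has modulus at least $C_\eta^{-1}e^{-P(j,\tau)}\ge C_\eta^{-1}e^{\kappa n}$. Take four constant vector fields with distinct directions, in a chart of a finite atlas containing $\Gamma_\tau$. For one of them, say $V_0$, the pulled back field
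\[V(s)=Df^{-n}(\Gamma_\tau(s))\,V_0\]
makes an angle at most $e^{-\kappa n/2}$ with the leaf at $x'_j$.

The field $V$ is obtained by multiplying $n/K$ matrices of $C^{r+1}$ norm at most $e^{CK}$. So $\|V\|_{C^{r+1}}\le e^{Cn}$ and $|V|\ge e^{-Cn}$ for large $n$, with $C$ independent of $r$. Apply Lemma \ref{subdiv} to $V$ at order $r+1$. On each of the resulting intervals, the curve $(\Gamma_j,\R V)$ of $\hat M$ has $C^{r+1}$ norm at most $C_\eta$ and speed at least $e^{-Cn}$. Apply the lemma again to the derivative of this curve, and cut down to speed $\eps$. At an additional cost $C\eta n$, we know a straight curve $\hat\Gamma\subset\hat M$ over a subarc of $\Gamma_j$, whose core contains $z=(x'_j,\R V)$.

By the choice of $\kappa'$, the backward orbit of $z$ stays within $e^{-\kappa n/4}+C_\eta\theta$ of $\hat x_t$ for $t_1\le t\le j$. This distance tends to $0$ as $k\to\infty$.

\medskip\noindent\emph{Step 4: the past is too cheap.}
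Follow $z$ in the backward tree of $\hat\Gamma$, from time $j$ to time $t_1$. On an interval $[t_i-T,t_i]$ with $i\ge2$, apply Proposition \ref{rough} to the current node, and then (T2). The cost of the branch there is at most
\[(\lambda-\alpha+2\eta)T\le R(t_i-T,t_i)-\alpha T/2+2\eta T .\]
On an interval $I=[t_{i-1},t_i-T]$, Lemma \ref{list} applies by \eqref{fresh}. With (T2), the cost there is at most the increment of $R$ on $I$, plus $C\sqrt\eta|I|+C_\eta$.

Specifying the times $t_i$, $t_*$ and the integer parts of the increments used costs $O(n\log T/T)$. The final node determines the orbit of $x$ on $[t_1,\tau]$ up to $4\eps$. The total cost is at most
\[R(t_1,\tau)-\tfrac12(l-1)\alpha T+C\sqrt\eta n+C_\eta n\frac{\log T}T\ \le\ R(t_1,\tau)-\frac{\alpha\kappa''}{20}\,n .\]
The intervals $[t_1,\tau]$ have length between $n$ and $2n$, and they cover a set of lower density at least $\delta/4$. A disjoint subfamily covers at least a third as much. The saving does not depend on $\eta$, so this contradicts Lemma \ref{saving}.
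\end{proof}

\subsection{Nested intervals: proof of Proposition \ref{open}}

For a good time $j$ with $m(j)<\infty$, put
\[e(j)=\frac{R(j,m(j))}{B(j,m(j))}\le C .\]
Let $e_*$ be the infimum of the numbers $e\ge0$ for which $\{j:e(j)>e\}$ is negligible. The next lemma is the only place where (D) is used.

\begin{lemm}\label{golden}
We have $e_*\le d(1+d)e_*$. Hence $e_*=0$.
\end{lemm}

\begin{proof}
Fix $\kappa>0$. Remove from $G$ the set $E_\kappa$ and the times with $e(j)>e_*+\kappa$. Call the result $G'$. By Proposition \ref{key}, it satisfies (G3).

Let $j$ be good with $m=m(j)<\infty$, and let $n=m-j$. Assume that the times $t\in[j,m]$ for which $[t,t+T]$ misses $G'$ contribute at most $\kappa n$ to $R(j,m)$. By (G3) and the maximal inequality, this excludes a set of $j$ whose density tends to $0$ when $k\to\infty$ and then $T\to\infty$. So it suffices to prove that, for large $k$,
\begin{equation}\label{goal}
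e(j)\le d(1+d)e_*+C\kappa .
\end{equation}

Normalize so that $S(j)=B(j)=0$. Let $v\in[j,m]$ satisfy \eqref{m} with $t=m$. Then
\begin{equation}\label{v}
P(v)\le R(v),\qquad P(v)\le S(m),\qquad R(m)\le R(v)+C,
\end{equation}
where the last inequality comes from \eqref{norecord}.

Let $j_1$ be the last element of $G'\cap[j,v]$ with $P(j_1)\le P(v)+2\kappa n$. If there is none, let $j_1=j$. By \eqref{speed} and (G1), $P(j_1)\ge(2+1/\rho)R(j_1)-C$. In both cases $(2+1/\rho)R(j_1)\le R(v)+C\kappa n$. Since $1+d=(2\rho+1)/(\rho+1)$, this gives
\begin{equation}\label{first}
R(j,m)\le(1+d)\,R(j_1,v)+C\kappa n .
\end{equation}

Every $j'\in G'\cap(j_1,v]$ satisfies $P(j',v)<-2\kappa n\le-\kappa(v-j')-L$. As $j'\notin E_\kappa$, it follows that $m(j')\le v$. Select intervals $J=[j',m(j')]$ from left to right, each time taking the first such $j'$ not yet covered. They are disjoint and contained in $[j_1,v]$. There are at most $n/L_k$ of them. Let $B'$ be the sum of the increments of $B$ on these intervals.

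An uncovered time $t\in(j_1,v]$ either lies within $T$ before a selected interval or before $v$, or is such that $[t,t+T]$ misses $G'$. Therefore
\begin{equation}\label{second}
R(j_1,v)\le(e_*+\kappa)B'+C\kappa n .
\end{equation}

It remains to bound $B'$. Consider a selected interval $J=[j',m']$. By \eqref{m}, some $v'\in J$ satisfies $S(j',m')\ge P(j',v')$. Since $j'\notin E_\kappa$, we have $P(j',v')\ge-\kappa|J|-C$. So $N(j',m')\ge B(j',m')-\kappa|J|-C$. On the complementary intervals of $[j,v]$ we use \eqref{speed}. Summing,
\[N(v)\ge B'-\rho\big(B(v)-B'\big)-C\kappa n .\]
On the other hand, by \eqref{speed} and \eqref{v},
\[\rho B(v,m)+C\ge S(v,m)\ge P(v)-S(v)=N(v).\]
These two inequalities give $(1+\rho)B'\le\rho B(m)+C\kappa n$, that is,
\begin{equation}\label{third}
B'\le d\,B(j,m)+C\kappa n .
\end{equation}
As $B(j,m)\ge\beta n$, inequality \eqref{goal} follows from \eqref{first}, \eqref{second} and \eqref{third}.
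\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Let $e>0$. By Lemma \ref{golden}, apart from a negligible set, each good $j$ with $u(j)<\infty$ begins an interval $I=[j,m(j)]$ on which $R$ increases by at most $e|I|$. A union of intervals has a subcover of multiplicity two. So, per unit of time, $R$ increases by at most $2e$ on the union of these intervals. Each $I$ contains $[j,j+T_0]$, where $R$ increases by at least $1$. Hence these times $j$ have density at most $2eT_0$.
\end{proof}

\section{Closing a neutral block}\label{s4}

We now prove Proposition \ref{main} when $\mu$ is not transversally smooth. Suppose $c_*<1$. We construct a saddle of $X$ with exponent less than $\chi$. We choose in this order $T$ large, $c>0$ small, $\eta$ small, $\theta$ small and $k$ large.

\paragraph{Times with boxes of uniform size.}
Let $G^\circ$ be the set of good times with $u(j)=\infty$. For each pair of consecutive elements $j_1<j_2$ of $G^\circ$, discard the times $j\le j_1$ with $j_1-j+1<c(j_2-j_1)$. This removes a set of density at most $c$.

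Let $j\in G^\circ$ be a remaining time, let $t\ge j$, and let $j_1$ be the last element of $G^\circ$ not exceeding $t$. Then $j_1-j+1\ge c(t-j)/2$, and so
\[P(t)-R(t)\ge N(j_1)-L\ge N(j)+\beta(j_1-j)-2L\ge N(j)+\tfrac12\beta c\,(t-j)-C .\]
Take $\eta$ so small that $2\sqrt\eta<\beta c/2$ and that the irregular good times have upper density at most $c$. Discard these times too. By \eqref{reg}, every remaining $j$ satisfies $\ell_t\ge C_\eta^{-1}H_t$ for all $t\ge j$. Thus Lemma \ref{boxes} applies on $[j,\infty)$ with $\theta$ independent of $j$ and $k$.

Fix a saddle $p\in X$, and a compact Pesin set $\Pi$ for $\mu$ of measure close to $1$. On $\Pi$ the local invariant manifolds have uniform size, curvature and angle. Take $\theta$ small with respect to these bounds. By the inclination lemma, compact pieces $W^u_0$ and $W^s_0$ of the invariant manifolds of the orbit of $p$ approximate all these local manifolds within $\theta^3$ in $C^1$. Finally, discard the times $j$ for which $\hat x_j$ is not within $\theta^2$ of the lift of $\Pi$.

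Let $G''$ be the set of remaining times. By Proposition \ref{open} and (G2), $G\setminus G''$ has upper density at most $4c$.

\paragraph{A long gap with little expansion.}
By (G4), the gaps of $G''$ longer than $n_k$ have lower density at least $(1-c_*)/2$. Let $t$ be a time in such a gap. Then $[t,t+T]$ misses $G$, or meets $G\setminus G''$, or contains the end of the gap. By (G3), the increase of $R$ in these gaps is at most $o_T(1)+CTc+o_k(1)$ per unit of time. With our order of choices, there are $j<j'$ in $G''$ such that
\[n=j'-j\ge n_k,\qquad R(j,j')\le\chi n/4 .\]

\paragraph{The periodic orbit.}
Consider the boxes $Q_t$ based at $j$, for $j\le t\le j'$. The box $Q_j$ has size bounded from below, and $W_0^u$ contains a horizontal curve of $Q_j$. Since $j'$ is regular, the length of $Q_{j'}$ is also bounded from below. The set $W^s_0$ crosses every horizontal curve of $Q_{j'}$ near its middle, at an angle bounded from below. None of these bounds depends on $k$.

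By the inclination lemma, there is a time $n'$, bounded independently of $k$, such that $f^{n'}$ maps a vertical strip of $Q_{j'}$ across $Q_j$ and preserves the horizontal cones. Compose with the maps of Lemma \ref{boxes}. For $k$ large we obtain a hyperbolic branch of $f^{n+n'}$ from a vertical strip of $Q_j$ onto a horizontal strip of $Q_j$.

The fixed point $p'$ of this branch is a saddle. Its stable manifold crosses $Q_j$ vertically, so it meets $W^u_0$ transversally. The unstable manifold of its orbit contains a horizontal curve of $Q_{j'}$, so it meets $W_0^s$ transversally. Hence $p'\in X$. By Lemma \ref{boxes} and \eqref{reg}, the logarithm of its unstable multiplier is at most
\[U(j,j')+\eta n+O(1)\le R(j,j')+2\sqrt\eta\,n+O(1).\]
Thus $\lambda^+(p')\le\chi/2$ for $\eta$ small and $k$ large. This contradiction shows that $c_*=1$.\qed

\section{Transversally smooth H\'enon maps}\label{s5}

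\begin{prop}\label{rigid}
Let $f$ be a H\'enon map with $0<|b|<1$, and let $\mu$ be transversally smooth. Then all the saddles of $X$ have the same unstable exponent.
\end{prop}

This gives $\lambda_k=\lambda$, hence $c_*=1$, and completes the proof of Proposition \ref{main}.

We first extend the unstable lamination of a horseshoe to a holomorphic foliation. We then use Lelong's principle that the order of growth is essentially constant in a holomorphic family of entire functions \cite{LG}. Other rigidity results for foliations of H\'enon maps can be found in \cite{CD}.

The extension comes from a variant, for laminations, of the theorem of Bernstein and Siciak on separately analytic functions \cite{Si}. It is proved in Appendix \ref{aC}. Let $\mathbb D$ be the unit disc. Fix $0<\vartheta<1$, and for $s,s'\in\{0,1\}^{\mathbb N}$ put $\delta(s,s')=\vartheta^{i}$, where $i$ is the length of their common prefix.

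\begin{lemm}\label{cross}
Let $\theta$ be small in terms of $\vartheta$. Let $g_s,h_s:\mathbb D\to\mathbb D$ be holomorphic, with derivatives at most $1/10$ and values at $0$ at most $\theta$ in modulus. Suppose that $|g_s-g_{s'}|$ and $|h_s-h_{s'}|$ are everywhere at least $\theta^{7/4}\delta(s,s')$. Let $\varphi$ be a bounded function on the union of the discs $\{y=g_s(x)\}$ and $\{x=h_s(y)\}$, which is holomorphic on each of them. Then some holomorphic function on $\{|x|,|y|<2\theta\}$ coincides with $\varphi$ on all the discs $\{y=g_s(x)\}$.
\end{lemm}

\begin{proof}[Proof of Proposition \ref{rigid}]
Any two saddles of $X$ lie in a horseshoe $\Lambda$ related to $\mu$. Passing to an iterate, of degree $\mathsf d$, we may assume that $\Lambda$ is mixing and contains a fixed point $p$, with multipliers $\mathsf u$ and $\mathsf s$. The Jacobian is the constant $\mathsf{us}$. We work in $\C^2$.

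\medskip\noindent\emph{A holomorphic foliation.}
For $z\in\Lambda$, restrict $\hat f$ to the tangent lines based on the complex local stable manifold of $z$. Near $\hat z$, in local coordinates, this is a sequence of contractions. Let $A_n$ be the derivative of the $n$-th iterate at $\hat z$. Then $\|A_n^{-1}\|\|A_n\|^2\le C|\mathsf{us}|^n$. So $A_n^{-1}\circ\hat f^n$ converges, on a ball of uniform radius, to a holomorphic linearization which depends continuously on $z$.

The preimage of the weak invariant line is a holomorphic line field $\mathcal L_z$ on a stable disc of uniform radius. For periodic $z$ it is the field defined in the introduction. Periodic points and their homoclinic points are dense. So transversal smoothness gives $\mathcal L_z(z')=E^u(z')$ for every $z\in\Lambda$ and every $z'\in\Lambda$ on this disc.

Take linear coordinates at $p$ along $E^u$ and $E^s$. Choose a family of unstable discs of $\Lambda$ indexed by $\{0,1\}^{\mathbb N}$, using two different return words. Iterate it near $p$ until its distance to $p$ is of order $\theta$. At $x=0$ the distances between the discs are then at least $c\theta\,\delta(s,s')$, for a suitable $\vartheta$. The discs are disjoint graphs. By Harnack's inequality, over a smaller fixed disc their distances are at least $(c\theta\,\delta(s,s'))^{3/2}$. Do the same with stable discs.

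After a fixed rescaling and a change of $\vartheta$, Lemma \ref{cross} applies for small $\theta$. We take for $\varphi$ the slope of the tangent line on the unstable discs, and the slope of $\mathcal L_z$ on the stable discs. We obtain a holomorphic line field near $p$. By the identity principle it equals $\mathcal L_z$ on the chosen stable discs. Hence it is tangent to every local unstable disc of $\Lambda$ near $p$. By the identity principle again, it is invariant under $f$.

\medskip\noindent\emph{Parametrization of the leaves.}
Let $Y$ be the first integral of this foliation which restricts to a linearizing coordinate on $W^s(p)$. Then $Y\circ f=\mathsf sY$. Let $t\mapsto\psi_y(t)$ be the orbit of the Hamiltonian vector field of $Y$ starting at the point of $W^s(p)$ with $Y=y$. It is holomorphic for small $(y,t)$. Since the Jacobian is constant,
\begin{equation}\label{psi}
f\circ\psi_y(t)=\psi_{\mathsf sy}(\mathsf ut).
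\end{equation}

Let $z=\psi_y(0)$ belong to $\Lambda$. Along its real local unstable leaf, $|\psi_y'|=|dY|$ is inversely proportional to the separation from the neighbouring leaves of $\Lambda$. By the product formula for the derivative of the holonomy, this separation is proportional to the normal contraction along the past. As the Jacobian is constant, the ratio of the values of $|\psi'_y|$ at two points $w,w'$ of the leaf is
\[\lim_{n\to\infty}\frac{\|Df^n|E^u(f^{-n}w)\|}{\|Df^n|E^u(f^{-n}w')\|}.\]
So $\psi_y$ is the linearizing parametrization of the unstable manifold of $z$. In particular it extends to an entire curve.

We recall how its order of growth is computed; compare \cite{BS}. The Green function satisfies $G^+\circ f=\mathsf d\,G^+$, and $G^+=\log^+\|\cdot\|+O(1)$ on unstable manifolds. Normalize the unstable parametrizations of $\Lambda$ to have unit speed at $0$. By compactness, the maximum of $G^+$ on the image of a large fixed disc lies between two positive constants. So the maximum of $G^+\circ\psi_y$ is comparable to $\mathsf d^n$ on a disc of radius comparable to $\|Df^n|E^u(f^{-n}z)\|$. Hence, if the past of $z$ has exponent $\lambda(z)$, the order of $\psi_y$ is $\log\mathsf d/\lambda(z)$.

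\medskip\noindent\emph{The order is constant.}
Write $\psi_y(t)=\sum c_n(y)t^n$. The $c_n$ are holomorphic near $0$, with $|c_n|\le C^{n+1}$. Put
\[\upsilon(y)=\limsup_{n\to\infty}\frac{\log|c_n(y)|}{n\log n}\le0 .\]
If $\psi_y$ is entire, $\upsilon(y)$ is minus the inverse of its order. Otherwise $\upsilon(y)=0$. Polynomial automorphisms preserve the order, so \eqref{psi} gives $\upsilon(\mathsf sy)=\upsilon(y)$.

By the Brelot--Cartan theorem \cite[\S3.4]{Ra}, the upper regularization of $\upsilon$ is subharmonic and equals $\upsilon$ outside a polar set. It is invariant under $y\mapsto\mathsf sy$, so it is constant by the maximum principle. Thus $\lambda(z)$ takes a single value outside a subset of $W^s(p)$ of Hausdorff dimension zero.

For a Gibbs measure $\nu$ on $\Lambda$, the points of $\Lambda\cap W^s(p)$ near $p$ with $\lambda(z)=\lambda^+(\nu)$ form a set of positive dimension. So all Gibbs measures have the same exponent. They are dense among the invariant measures of $\Lambda$, on which $\lambda^+$ is continuous. Therefore all the saddles of $\Lambda$ have the same exponent.
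\end{proof}

\appendix

\section{Proof of the subdivision lemma}\label{aA}

\begin{proof}[Proof of Lemma \ref{subdiv}]
Normalize so that $\min|v|=1$. Cover $[-\frac12,\frac12]$ by the middle halves of $C_rA^{1/r}$ intervals of length $C_r^{-1}A^{-1/r}$, and rescale each of them to $[-1,1]$. There $v$ is within $1/2$ in $C^r$ of its Taylor polynomial $Q$ of degree $r-1$. So $1/2\le|Q|\le2A$. The real polynomial $|Q|^2$ has at most $2r$ complex zeros. By Markov's inequality, none of them is within $C_r^{-1}A^{-2}$ of the interval.

Let $\Delta(s)$ be the minimum of $1$ and the distance from $s$ to these zeros. For $|s|\le1/2$, the modulus $|Q|$ varies by a factor at most $C_r$ on the interval of radius $\Delta(s)/2$ around $s$. Markov's inequality on this interval gives $\Delta(s)^i|Q^{(i)}|\le C_r|Q(s)|$. The same bound follows for $v$.

So the intervals centered at $s$, of length $c_r\Delta(s)$, have the required property when $c_r$ is small. Their middle halves cover $[-\frac12,\frac12]$, and $C_r\int ds/\Delta(s)\le C_r\log A$ of them suffice.
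\end{proof}

\section{Proof of the entropy bound for smooth line fields}\label{aB}

We prove Proposition \ref{rough}. Write $\lambda^-=\lambda^-(\mu)$. The exponents of $\hat\mu$ are $\lambda$, $\lambda^-$ and $\lambda^--\lambda$.

\subsection{Curvature of triples}

For three nearby points of $\hat M$, let $\curv$ be the area of their triangle divided by the cube of its diameter. On an arc of curvature at most $A\ge1$ and length at most $1/A$, every triple has $\curv\le CA$. A change of coordinates whose $C^2$ norm, and that of its inverse, are at most $A\ge2$ changes $1+\curv$ by a factor at most $A^C$.

Fix a small $\epsilon_1>0$, and consider Pesin charts for $\hat f$ along the orbit of a point $z_0$ of a compact Pesin set $\Pi\subset\hat M$ for $\hat\mu$. At time $i$, the inverse radius of the chart, its distortion, and the $C^2$ norm of $\hat f$ are at most $Ce^{\epsilon_1i}$. The derivative is $\epsilon_1$-close to a diagonal map whose rates are the three exponents up to $\epsilon_1$. Let $e_0$ be the unit vector of the unstable axis at time $0$.

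\begin{lemm}\label{triple}
There is $C_0$ with the following property. Let three orbits stay in these charts from time $0$ to time $t$, and let their differences $w_i,w_i'$ lie in the stable cone at time $t$. Put $r_i=\max(|w_i|,|w_i'|)$. If $|\det(e_0,w_0,w_0')|\ge C_0r_0^3$ and $t$ is large, then the triple has $\curv\ge e^{\beta t/2}$ at time $t$. The same holds in charts along a saddle orbit of $X$.
\end{lemm}

\begin{proof}
By invariance of the cones, the differences lie in the stable cone at all earlier times. So $r_i\le r_0e^{(\lambda^-+C\epsilon_1)i}$. Let $e_i$ be the normalized image of $e_0$ along the first orbit, and put $\Omega_i=\det(e_i,w_i,w_i')$. By Taylor's formula,
\[\Omega_{i+1}=c_i\Omega_i+O(e^{\epsilon_1i}r_i^3),\qquad|c_i|\ge e^{2\lambda^--\lambda-C\epsilon_1}.\]
After division by $c_0\cdots c_i$, the error is $O(r_0^3e^{(\lambda+\lambda^-+C\epsilon_1)i})$. This is summable, because $\lambda+\lambda^-\le-\beta$. So $|\Omega_t|\ge\frac12|c_0\cdots c_{t-1}\Omega_0|$ if $C_0$ is large. Hence $|\Omega_t|/r_t^3\ge e^{(\beta-C\epsilon_1)t}$.
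\end{proof}

\subsection{Three incompatible pasts}

Let $p\in X$ be a saddle, and $q\in W^s(p)$ a transverse homoclinic point with $E^u(q)\ne\mathcal L_p(q)$. Let $\Lambda$ be a horseshoe containing both. We use Sarig's coding \cite{Sa}, in the irreducible form of \cite[\S3]{BCS1}. It provides an irreducible countable Markov shift $(\Sigma,\sigma)$ and a semiconjugacy $\pi:\Sigma\to M$ with the following properties.
\begin{itemize}
\item The map $\pi$ and the directions $E^u$, $E^s$ are H\"older on $\Sigma$. In particular the lift $\hat\pi:\Sigma\to\hat M$ sends sequences which agree on $[-i,i]$ to points at distance at most $C\vartheta^i$, for some $\vartheta<1$. Sequences with the same future are sent into one local stable manifold, whose geometry is controlled by the first symbol.
\item The shift can be chosen so that a compact invariant subset of $\Sigma$ is mapped finite-to-one onto $\Lambda$.
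\item The measure $\mu$ lifts to an ergodic equilibrium measure $\tilde\mu$ of a H\"older potential, with entropy $\lambda$.
\end{itemize}
By the structure of such equilibrium measures \cite{BuS}, typical cylinders of length $T$ have measure $e^{-\lambda T+o(T)}$. Moreover, given a symbol and a word which may precede it, the conditional probability of this word is bounded from below over all futures beginning with that symbol.

We take $\epsilon_1$ small with respect to $\beta$ and $|\log\vartheta|$. Let $z^*$ be a point of the support of the restriction of $\tilde\mu$ to $\hat\pi^{-1}\Pi$. Choose $T_2$ so that $C\vartheta^{T_2}$ is much smaller than the radius of the charts on $\Pi$.

\begin{lemm}\label{words}
There are an integer $T_1>T_2$ and three cylinders on $[-T_1,T_1]$, all agreeing with $z^*$ on $[-T_2,T_1]$, with the following property. Let $Y$ be the set of sequences in $\hat\pi^{-1}\Pi$ which agree with $z^*$ on $[-T_2,T_1]$. Take one point in each cylinder. Then their images satisfy $|\det(e_0,w_0,w_0')|\ge C_0r_0^3$ in the chart of any point of $\hat\pi(Y)$, and their mutual distances are bounded from below.
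\end{lemm}

\begin{proof}
Lift $q$ to a sequence $\tilde q$ in the compact set above $\Lambda$. By finiteness of the fibres, it is forward asymptotic to a periodic sequence $\tilde p$ above $p$. Let $l$ be the period of $\tilde p$, and $\mathsf u,\mathsf s$ the multipliers of $f^l$ at $p$. For $i$ large, the sequences $\tilde p$, $\sigma^{il}\tilde q$ and $\sigma^{(i+1)l}\tilde q$ have the same future. In the linearizing coordinates of the introduction, $\hat q$ lies on neither axis. So the image of this triple has $\curv$ comparable to $|\mathsf{us}|^{-i}$. Fix $i$ so large that it satisfies strictly the inequality of Lemma \ref{triple} along the orbit of $p$.

Now replace the common future by the following one: the future of $\tilde p$ for $n$ periods, then a fixed connecting word, then the symbols of $z^*$ from $-T_2$ on. As $n\to\infty$, the new triple converges to the old one. Its orbits stay in the charts of $p$ until time $nl-O(1)$. At that time they lie over one local stable manifold close to that of $p$, so their differences are in the stable cone. By Lemma \ref{triple}, $\curv$ at that time tends to infinity with $n$.

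This remains true a bounded number of steps later, at the time corresponding to the coordinate $0$ of $z^*$. The triple then lies on the two-dimensional local stable manifold of $\hat\pi z^*$. This surface is uniformly transverse to the unstable axis of the charts under consideration. So the required inequality holds strictly for $n$ large. Fix such an $n$. The inequality persists on cylinders around the three sequences if $T_1$ is large.
\end{proof}

Note that $\tilde\mu(Y)>0$. There is $c>0$ such that each of the three past words has conditional probability at least $c$, given any future agreeing with $z^*$ on $[0,T_1]$.

\subsection{Counting}

By Egorov's theorem there are compact sets $\tilde A_T\subset\Sigma$, with $\tilde\mu(\tilde A_T)\to1$, on which the following hold uniformly.
\begin{itemize}
\item For $0\le t\le T$, the cylinder on $[-T,-t]$ has measure at least $e^{-\lambda(T-t)-o(T)}$.
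\item The Pesin constants are $e^{o(T)}$ at all times in $[-T,0]$.
\item The orbit visits $Y$ at least $\tilde\mu(Y)T/3$ times in $[-T+T_1,-T/2]$.
\end{itemize}
Put $A_T=\hat\pi(\tilde A_T)$. Let $\gamma$ be a straight curve. To each point of its core within $e^{-T^2}$ of $A_T$, attach a corresponding sequence of $\tilde A_T$. The error $e^{-T^2}$ remains superexponentially small during $T$ iterates. A word on $[-T,0]$ determines the orbit up to $\eps/2$, except during a time $C_\eta$ at both ends. So it is enough to count words.

Let $\kappa>0$ be small. At each of these points write $\gamma'=v^u+v^s$, according to the Oseledets splitting of the attached point. Here $v^s$ lies in the two-dimensional stable space.

\medskip\noindent\emph{Points with $|v^s|\le e^{-\kappa T}$.}
During the first $t_1=\kappa T/C$ backward iterates, the speed of $\gamma$ at such a point is at most $e^{o(T)}$. Divide $\gamma$ into $e^{o(T)}$ subarcs. Then no cut occurs along the backward branch of the point during this time. This gives $e^{\eta t_1+o(T)}$ possibilities on $[-t_1,0]$. There are at most $e^{\lambda(T-t_1)+o(T)}$ words on $[-T,-t_1]$. For $\eta\le\lambda/2$, the total is at most $e^{\lambda T-\lambda t_1/2+o(T)}$.

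\medskip\noindent\emph{Points with $|v^s|>e^{-\kappa T}$.}
After $t_0=C\kappa T$ backward iterates, the tangent line at such a point is within $e^{-\kappa T}$ of the stable space. Divide $\gamma$ into $e^{C'\kappa T}$ subarcs, with $C'$ large and independent of $\kappa$. For each subarc containing such a point, the image under $\hat f^{-t_0}$ has curvature at most $e^{C'\kappa T}$. Its length, and the variation of its tangent line, are at most $e^{-\kappa T}$. So its triples have $\curv\le Ce^{C'\kappa T}$. Also, its chords lie in the stable cone of the chart at time $-t_0$ of each attached point. Take $\kappa$ so small that $t_0<T/4$ and $C'\kappa<\beta/10$.

Fix a subarc. Let $\mathcal W$ be the set of words on $[-T,0]$ of the sequences attached to its points of this second kind. For $T/2\le t\le T-T_1$, call a word on $[-t,0]$ \emph{marked} if it is the end of one of these sequences $z$, with $\sigma^{-t}z\in Y$.

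We claim that a marked word cannot be extended in $\mathcal W$ by all three past words of Lemma \ref{words}. Suppose that it can. The three sequences agree with $z$ on $[-t-T_2,0]$. At time $-t+i$ their images are within $C\vartheta^{\min(i+T_2,\,t-i)}$ of that of $z$. So they stay in the charts of $z$ from time $-t$ to time $-t_0$. In the first half of $[-t,0]$ this follows from the choice of $\epsilon_1$ and $T_2$. In the second half it follows because the charts have radius $e^{-o(T)}$. At time $-t_0$ the differences are in the stable cone. Lemma \ref{triple} gives $\curv\ge e^{\beta T/8}$. This contradicts the bound $Ce^{C'\kappa T}$, and the claim is proved.

Now draw a sequence according to $\tilde\mu$, and reveal its symbols from $0$ backward. Each time the revealed word is marked, the next $T_1$ symbols are incompatible with $\mathcal W$ with conditional probability at least $c$. Every word of $\mathcal W$ passes at least $\tilde\mu(Y)T/(4T_1)$ such tests on disjoint blocks. So the union of the cylinders of $\mathcal W$ has measure at most $e^{-\alpha_0T}$, where $\alpha_0>0$ does not depend on $\kappa$. Each cylinder has measure at least $e^{-\lambda T-o(T)}$. Summing over the subarcs, there are at most $e^{(\lambda-\alpha_0+C'\kappa)T+o(T)}$ words.

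Choose $\kappa$ with $C'\kappa<\alpha_0/2$. Both kinds of points then give an exponential saving which does not depend on $\eta$. This proves Proposition \ref{rough}.\qed

\section{Proof of the extension lemma}\label{aC}

\begin{proof}[Proof of Lemma \ref{cross}]
We use Newton interpolation alternately in the two variables. Choose $s_1,s_2,\dots$ inductively, so that $s_{n+1}$ maximizes $m_n(s)=\prod_{i\le n}\delta(s,s_i)$. Let $M_n$ be the maximum. The mean of $\log m_n$ for the uniform measure is $n\log\vartheta$. So $M_n\ge\vartheta^n$, and the $s_i$ are distinct.

We construct functions $\varphi_n$ on the union of the discs with index $s\notin\{s_1,\dots,s_n\}$. They are holomorphic on each disc, and satisfy $|\varphi_n|\le K_n/m_n(s)$ on the two discs of index $s$. Start with $\varphi_0=\varphi$. Given $\varphi_n$, write $g=g_{s_{n+1}}$ and $h=h_{s_{n+1}}$, and put
\[A_n(x)=\varphi_n(x,g(x)),\qquad\varphi_n^*=\frac{\varphi_n-A_n(x)}{y-g(x)},\qquad B_n(y)=\varphi_n^*(h(y),y),\qquad\varphi_{n+1}=\frac{\varphi_n^*-B_n(y)}{x-h(y)} .\]
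We have $|A_n|\le K_n/M_n\le K_n/m_n(s)$ for every $s$.

On a vertical disc, $y-g(x)$ has exactly one zero. It is simple, and the numerator of $\varphi_n^*$ vanishes there. By the maximum principle, $|\varphi_n^*|\le CK_n/m_n(s)$ on that disc. In particular $|B_n|\le CK_n/M_n$. On a horizontal disc of index $s\ne s_{n+1}$, the separation hypothesis gives $|\varphi_n^*|\le2\theta^{-7/4}K_n/m_{n+1}(s)$. The same two arguments apply to the second division, with the two families exchanged. Hence we may take $K_{n+1}=C\theta^{-7/4}K_n$.

Consider the series
\[\Phi(x,y)=\sum_{n\ge0}\Big(A_n(x)+\big(y-g_{s_{n+1}}(x)\big)B_n(y)\Big)\prod_{i\le n}\big(y-g_{s_i}(x)\big)\big(x-h_{s_i}(y)\big).\]
For $|x|,|y|<2\theta$, its $n$-th term is $O\big((C\theta^{1/4}/\vartheta)^n\big)$. So it converges when $\theta$ is small. On each disc of index $s_i$ the series terminates, and its sum is $\varphi$ by construction. Every horizontal disc meets the vertical discs of indices $s_i$ at infinitely many points, which lie in a compact part of the bidisc. By the identity principle, $\Phi=\varphi$ on every horizontal disc.
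\end{proof}

\end{document}
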